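# Hölder continuity of the gradient for orthotropic and fully nonlinear degenerate equations in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak solutions of the orthotropic $p$-Laplace equation $\sum_i\partial_i(|\partial_iu|^{p-2}\partial_iu)=f$, with $p\ge2$ and $f$ bounded, are locally $C^{1,\alpha}$ in every dimension. Continuity of the gradient was previously known only in the plane. This is a case of a general estimate for fully nonlinear elliptic and parabolic equations that degenerate on a union of subspaces of gradient space. The same estimate gives $C^{1,\alpha}$ regularity for $u_t=|Du|^\gamma F(D^2u)+f$, for every $\gamma\ge0$ and every uniformly elliptic $F$.

## 1. Introduction

### 1.1 Previous results

Imbert and Silvestre [IS] proved interior $C^{1,\alpha}$ estimates for $|Du|^\gamma F(D^2u)=f$. This equation degenerates at a single value of the gradient. We treat two problems that have remained beyond that theory.

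**Degeneracy on hyperplanes.** The orthotropic, or pseudo, $p$-Laplace equation

$$\sum_{i=1}^n\partial_i\big(|\partial_iu|^{p_i-2}\partial_iu\big)=f,\qquad p_i\ge2,\tag{1}$$

can lose ellipticity as soon as one partial derivative vanishes.

Lipschitz regularity goes back to Ural'tseva and Urdaletova [UU], under restrictions on the exponents. For equal exponents $p\ge2$ it was proved by Demengel [De] and by Bousquet, Brasco, Leone and Verde [BBLV1]. Bousquet and Brasco [BB2] proved it for bounded solutions with $f=0$ and arbitrary $p_i\ge2$. Lipschitz estimates are also known for parabolic [BBLV2], fully nonlinear [BD] and general-growth [LOS] versions.

In the plane, with $f=0$, Bousquet and Brasco [BB1] proved $C^1$ regularity; see also Lindqvist and Ricciotti [LR]. Katgi [K] recently obtained the sharp planar class $C^{1,1/(p-1)}$ for equal exponents. These arguments are two-dimensional. To my knowledge, for $n\ge3$ continuity of the gradient has been open for every $p>2$, even when $f=0$. It does not follow from strict convexity of the energy alone, by Mooney's example in $\mathbb R^4$ [M].

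**The parabolic Imbert–Silvestre equation.** For $u_t=|Du|^\gamma F(D^2u)+f$, Hölder gradient estimates are known when $F$ is convex or concave [LLY, LLYZ]. For general $F$ and $\gamma\neq0$, they are known when $|\gamma|+\Lambda/\lambda-1$ is small [W]. The corresponding $p$-Laplace type equations are treated in [IJS].

### 1.2 New results

Fix an orthogonal splitting $\mathbb R^n=E_1\oplus\dots\oplus E_J$, exponents $\gamma_1,\dots,\gamma_J\ge0$, and constants $0<\lambda\le\Lambda$. A constant is *universal* if it depends only on these data. We write $P_i$ for the component of $P$ in $E_i$, and

$$X[\xi]=X\xi\cdot\xi,\qquad Q_r=B_r\times(-r^2,0].$$

A *weight* is a family $W$ of continuous maps $W_i:E_i\to E_i$. We associate with it the matrix $A_W(P)=\bigoplus_i|W_i(P_i)|\,I_{E_i}$. The model weight $V$ is

$$V_i(\xi)=|\xi|^{\gamma_i-1}\xi\quad\text{if }\gamma_i>0,\qquad V_i\equiv\text{a fixed unit vector}\quad\text{if }\gamma_i=0.$$

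Let $\mathcal G(W)$ be the set of continuous operators $G(P,X)$ with $G(P,0)=0$ that satisfy the following two conditions.

**(G1)** For every $N\ge0$,
$$\lambda\operatorname{tr}(A_W(P)N)\le G(P,X+N)-G(P,X)\le\Lambda\operatorname{tr}(A_W(P)N).$$

**(G2)** If $\kappa_i>0$ and $X[\xi]-Y[\eta]\le\sum_i\kappa_i|\xi_i-\eta_i|^2$ for all $\xi,\eta$, then
$$G(P,X)-G(Q,Y)\le\Lambda\sum_i\kappa_i\,|W_i(P_i)-W_i(Q_i)|.$$

We write $u\in\mathcal S(W,M)$ in a cylinder if $u$ is continuous there and, for some $G\in\mathcal G(W)$,
$$-M\le u_t-G(Du,D^2u)\le M$$
holds in the viscosity sense in the interior. Elliptic equations correspond to time-independent $u$.

**Theorem 1.** *There is a universal $\alpha\in(0,1)$ with the following property. If $u\in C(\overline{Q_1})$ and $u\in\mathcal S(V,M)$ in $Q_1$, then $u$ is differentiable in $x$ in $Q_{1/2}$, and there*

$$|Du(x,t)-Du(y,s)|\le C\big(|x-y|+|t-s|^{1/2}\big)^\alpha,\qquad |u(x,t)-u(x,s)|\le C|t-s|^{\frac{1+\alpha}2}.$$

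*The constant $C$ depends only on the universal data, $M$ and $\operatorname{osc}_{Q_1}u$.*

**Corollary 2.** *Let $n\ge2$, let $p_1,\dots,p_n\ge2$, and let $f\in L^\infty_{\rm loc}$. Every continuous weak solution of (1), or of its parabolic version, has a locally Hölder continuous spatial gradient. The exponent $\alpha$ depends only on $n$ and the $p_i$. In particular, the following functions are $C^{1,\alpha}_{\rm loc}$:*

1. *every $W^{1,p}_{\rm loc}$ solution of (1), when all $p_i$ equal $p$;*
2. *every locally bounded local minimizer of $\int\sum_i|\partial_iu|^{p_i}/p_i$.*

**Corollary 3.** *Let $F$ be uniformly elliptic, with the convention that $F$ is increasing, and let $F(0)=0$. Let $f$ be bounded and continuous. The estimates of Theorem 1 hold for viscosity solutions of*

$$u_t=|Du|^\gamma F(D^2u)+f\qquad(\gamma\ge0)$$

*and of*

$$u_t=F\big(\Theta\,D^2u\,\Theta\big)+f,\qquad\Theta=\operatorname{diag}\big(|\partial_iu|^{\gamma_i/2}\big)\qquad(\gamma_i\ge0).$$

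The stationary case of the first equation is the one studied in [IS]. Our exponent comes from compactness and is not explicit. For (1) with equal exponents it cannot exceed $1/(p-1)$, because $|x_1|^{p/(p-1)}-|x_2|^{p/(p-1)}$ is a solution. We do not treat the singular range $p_i<2$.

### 1.3 Method

The main step is a Liouville theorem: ancient solutions with bounded gradient are affine in $x$. A strong maximum principle at an arbitrary extreme point of the gradient range is not available, since the equation may degenerate there.

We therefore choose the extreme point that maximizes $|P|^2+\sum_i|P_i|$. At this point the range has a corner in every degenerate direction, and it has an outer normal with no degenerate component. This geometry allows a strong maximum principle that uses diffusion only in nondegenerate directions (Proposition 10). The proof of Theorem 1 uses neither De Giorgi nor Krylov–Safonov theory.

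Several ingredients are borrowed:

- Doubling variables with a concave modulus is due to Ishii and Lions [IL]. It was adapted to orthotropic operators in [De, BD].
- Compactness over equations with shifted gradients is the strategy of [IS].
- The rigidity forced by a line of maximal slope comes from the theory of infinity harmonic functions [CEG].
- The final iteration is a form of DiBenedetto's intrinsic scaling [DB].

## 2. Preliminaries

Set
$$\Gamma=\max_i\gamma_i,\qquad p_i=2+\gamma_i,\qquad p_*=2+\Gamma,$$
$$\theta=\min\big(\{1\}\cup\{\gamma_i:\gamma_i>0\}\big),\qquad\beta=\frac{\theta}{4(1+\Gamma)}.$$
Each $V_i$ is positively homogeneous of degree $\gamma_i$ and locally $\theta$-Hölder. It is smooth and nonzero away from the origin.

A bound on $Du$ means that every $u(\cdot,t)$ is locally Lipschitz and that the bound holds at its points of differentiability.

### 2.1 Examples

**(a)** Let $G=F(\Theta(P)X\Theta(P))$ with $\Theta=A_V^{1/2}$. Condition (G1) is immediate. Testing the hypothesis of (G2) on $(\Theta(P)\xi,\Theta(Q)\xi)$ gives
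$$\Theta(P)X\Theta(P)-\Theta(Q)Y\Theta(Q)\le\bigoplus_i\kappa_i\big(|V_i(P_i)|^{1/2}-|V_i(Q_i)|^{1/2}\big)^2I_{E_i}.$$
Since $(\sqrt a-\sqrt b)^2\le|a-b|$, condition (G2) follows after enlarging $\Lambda$.

**(b)** Let $G=\sum_iG_i(P_i,X_{ii})$, where $X_{ii}$ is the diagonal block of $X$. Suppose that $G_i(P_i,0)=0$, that $G_i$ satisfies (G1) on $E_i$, and that
$$|G_i(P_i,S)-G_i(Q_i,S)|\le C|V_i(P_i)-V_i(Q_i)|\,\|S\|.$$
Given $X,Y$ as in (G2), define $S[\xi]=\min_{\eta\in E_i}(Y[\eta]+2\kappa_i|\xi-\eta|^2)$ on $E_i$. Since $Y_{ii}\ge-\kappa_iI$, we have $X_{ii}\le S\le Y_{ii}$ and $\|S\|\le2\kappa_i$. Hence
$$G_i(P_i,X_{ii})-G_i(Q_i,Y_{ii})\le G_i(P_i,S)-G_i(Q_i,S),$$
and (G2) follows. This covers $|P|^\gamma F(X)$, with $J=1$, and the operator $\sum_i(p_i-1)|P_i|^{p_i-2}X_{ii}$ of (1), with $J=n$.

### 2.2 Scaling and compactness

Let $S=\bigoplus_i r_iI_{E_i}$, with $r_i>0$, and let $T,H>0$ and $\bar P\in\mathbb R^n$. Put
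$$\tilde u(x,t)=\frac{u(x_0+Sx,\,t_0+Tt)-\bar P\cdot Sx}{H}.\tag{2}$$
The operator for $\tilde u$ is $\frac THG(\bar P+HS^{-1}P,\,HS^{-1}XS^{-1})$. Substitution in (G1) and (G2) shows that $u\in\mathcal S(W,M)$ implies
$$\tilde u\in\mathcal S\Big(\tilde W,\frac{TM}H\Big),\qquad\tilde W_i(P_i)=\frac T{r_i^2}\,W_i\Big(\bar P_i+\frac H{r_i}P_i\Big).\tag{3}$$
In particular, the scaling $u(rx,r^2t)/r$ preserves $\mathcal S(W,0)$.

We call a weight *normalized* if
$$W_i(P_i)=V_i(a_i+b_iP_i),\qquad a_i\in E_i,\quad b_i\ge0,\quad|a_i|+b_i=1.$$
The parameters $(a,b)$ range over a compact set.

A *backward local maximum* at time $\bar t$ is a local maximum relative to $\{t\le\bar t\}$. Viscosity inequalities remain valid at such points. To see this, make the maximum strict, subtract $\sigma/(\bar t-t)$, and let $\sigma\downarrow0$.

**Lemma 4.** *Let $u\in\mathcal S(W,M)$ in $Q_r$, with $|Du-\bar P|\le\ell$ for some $\ell>0$. Suppose $\operatorname{tr}A_W(P)\le C_0$ for $|P-\bar P|\le2\ell$. Then*
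$$\operatorname*{osc}_{(-r^2,0]}u(0,\cdot)\le(1+4\Lambda C_0)\ell r+Mr^2.$$

*Proof.* Let $K>M+4\Lambda C_0\ell/r$ and $-r^2<t_1<t_2\le0$. Maximize
$$u-\bar P\cdot x-2\ell|x|^2/r-Kt$$
over $\overline B_{3r/4}\times[t_1,t_2]$. Comparison with $x=0$ shows that $|x|\le r/2$ at a maximum. The subsolution inequality then forces $t=t_1$. Hence $u(0,t_2)-u(0,t_1)\le\ell r+Kr^2$. The lower bound is symmetric. ∎

**Lemma 5.** *Let $u_k\in\mathcal S(W^k,M_k)$ in $Q_{R_k}$, with $W^k$ normalized, $R_k\to\infty$, $M_k\to0$, $|Du_k|\le L$ and $u_k(0,0)=0$. Along a subsequence, the parameters of $W^k$ converge to those of a normalized weight $W$, and $u_k$ converges locally uniformly in $\mathbb R^n\times(-\infty,0]$ to some $u\in\mathcal S(W,0)$.*

*Proof.* The $u_k$ are equicontinuous by Lemma 4. The operators $G_k$ are locally equi-Lipschitz in $X$ by (G1).

For $\epsilon>0$, the pair $(X,X+\epsilon I)$ satisfies the hypothesis of (G2) with $\kappa_i=\kappa:=1+\|X\|+\|X\|^2/\epsilon$. Therefore
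$$G_k(P,X)-G_k(Q,X)\le\Lambda\epsilon\operatorname{tr}A_{W^k}(Q)+\Lambda\kappa\sum_i|W_i^k(P_i)-W_i^k(Q_i)|.$$
So the $G_k$ are locally equicontinuous, and we can apply Arzelà–Ascoli. Conditions (G1) and (G2), and the viscosity inequalities, pass to locally uniform limits. ∎

### 2.3 A doubling inequality

For $\nu\in\mathbb R^n$ put
$$|\nu|_P^2=\sum_{i:\,\nu_i\ne0}\frac{|\nu_i|^2}{|W_i(P_i)|}.$$

**Lemma 6.** *Let $u\in\mathcal S(W,M)$. Suppose $u(x,t)-u(y,t)-\phi(x,y,t)$ has a backward local maximum at a spatially interior point, near which $\phi$ is $C^2$. At that point set $P=D_x\phi$ and $Q=-D_y\phi$. Suppose that there, for all $\xi,\eta,w$,*
$$D^2_{x,y}\phi[(\xi,\eta)]\le Z[\xi-\eta]-N[(\xi,\eta)]+\tau(|\xi|^2+|\eta|^2),$$
$$Z[w]+N[(0,w)]\le\mathcal K[w]:=\sum_i\kappa_i|w_i|^2,$$
*where $Z,N$ are nonnegative quadratic forms and $\tau,\kappa_i>0$. Then for every $\nu\ne0$ with $|\nu|_P<\infty$,*
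$$\begin{aligned}\phi_t+\lambda\,\frac{\frac12N[(\nu,-\nu)]-8Z[\nu]}{|\nu|_P^2}\le{}&2\Lambda\sum_i\kappa_i|W_i(P_i)-W_i(Q_i)|\\&+2\Lambda\tau\operatorname{tr}\big(A_W(P)+A_W(Q)\big)+2M.\end{aligned}$$

*Proof.* We use the parabolic theorem of sums [CIL, Theorem 8.3], with the perturbation described before Lemma 4. It gives symmetric matrices $X_0,Y_0$ such that
$$X_0\oplus(-Y_0)\le D^2_{x,y}\phi+\tau I,\qquad\phi_t\le G(P,X_0)-G(Q,Y_0)+2M.$$
Its hypothesis on time derivatives holds because $G$ is continuous. The matrices it provides stay bounded as the perturbation is removed.

Put $X=X_0-2\tau I$ and $Y=Y_0+2\tau I$. By (G1), this replacement costs at most the term containing $\tau$ in the conclusion. We now have
$$X[\xi]-Y[\eta]\le Z[\xi-\eta]-N[(\xi,\eta)].\tag{4}$$
In particular $Y\ge-\mathcal K$. Hence $\hat Y[\xi]=\min_\eta\big(Y[\eta]+2\mathcal K[\xi-\eta]\big)$ is a finite quadratic form, and (G2) gives
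$$G(P,\hat Y)-G(Q,Y)\le2\Lambda\sum_i\kappa_i|W_i(P_i)-W_i(Q_i)|.$$

By (4), $\hat Y\ge X$. Since $\hat Y[\nu]=\hat Y[-\nu]$, inequality (4) also gives
$$\begin{aligned}(\hat Y-X)[\nu]&=\min_w\big(Y[w-\nu]-X[\nu]+2\mathcal K[w]\big)\\&\ge\inf_w\big(N[(\nu,w-\nu)]-Z[2\nu-w]+2\mathcal K[w]\big)\\&\ge\tfrac12N[(\nu,-\nu)]-8Z[\nu].\end{aligned}$$
The last step uses $N[a+b]\ge\frac12N[a]-N[b]$ and $Z[a+b]\le2Z[a]+2Z[b]$.

Finally, $\nu=A_W(P)^{1/2}\tilde\nu$ for a vector with $|\tilde\nu|=|\nu|_P$. So (G1) yields
$$G(P,\hat Y)-G(P,X)\ge\lambda\operatorname{tr}\big(A_W(P)(\hat Y-X)\big)\ge\lambda\,\frac{(\hat Y-X)[\nu]}{|\nu|_P^2}.$$
Combining these inequalities proves the lemma. ∎

## 3. Lipschitz estimates

We say that $W$ satisfies $\mathrm H(C_0)$ if, for every $i$:

- on $\{|P_i|\le2\}$, the map $W_i$ is bounded by $C_0$ and has $\theta$-Hölder seminorm at most $C_0$;
- on $\{|P_i|\le1\}$, we have $|W_i(P_i)|\ge|P_i|^\Gamma/C_0$.

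Let $\omega(r)=r-r^{1+\beta}$.

**Lemma 7.** *For each $C_0\geq 1$ there is $r_0\in(0,\frac14]$, with $\omega'\ge\frac12$ on $[0,r_0]$, such that the following holds. Let $W$ satisfy $\mathrm H(C_0)$ and let $u\in\mathcal S(W,1)$. Let $B(y,t)$ be a smooth matrix function and $\chi(y,t)$ a smooth scalar function. Then*
$$u(x,t)-u(y,t)-\omega\big(|B(y,t)(x-y)|\big)-\chi(y,t)$$
*has no backward local maximum at a spatially interior point where*
$$0<r:=|x-y|\le r_0,\qquad B=I,\qquad|D\chi|\le C_0\sqrt r,$$
$$|DB|,\ |D^2B|,\ |B_t|,\ |D^2\chi|,\ |\chi_t|\le C_0.$$

*Proof.* Suppose there is such a point, with $r$ small. Let $\phi$ be the test function and put $e=(x-y)/r$. Constants may depend on $C_0$. We have
$$P=\omega'(r)e,\qquad|P-Q|\le C\sqrt r,\qquad|\phi_t|\le C.$$

Write $w=\xi-\eta$. In the direction $(\xi,\eta)$, the map $B(y,t)(x-y)$ has first derivative $w+O(r|\eta|)$ and second derivative $O(|\xi|^2+|\eta|^2)$. Since $\omega'\le1$ and $\omega''\le-\beta r^{\beta-1}$,
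$$D^2\phi[(\xi,\eta)]\le\frac2r|w-(e\cdot w)e|^2-\frac\beta2r^{\beta-1}(e\cdot w)^2+C(|\xi|^2+|\eta|^2).$$
The first two terms define $Z$ and $N$ in Lemma 6, and we may take $\kappa_i=3/r$.

Obtain $\nu$ from $e$ by deleting the components with $|e_i|<r^\beta$. Then $|\nu-e|^2\le Jr^{2\beta}$. For small $r$ it follows that
$$Z[\nu]\le2Jr^{2\beta-1},\qquad N[(\nu,-\nu)]\ge\tfrac\beta2r^{\beta-1},\qquad|\nu|_P^2\le Cr^{-\beta\Gamma}.$$
Since $\beta(1+\Gamma)=\theta/4$, Lemma 6 gives $r^{\theta/4-1}\le Cr^{\theta/2-1}+C$. This is false for small $r$. ∎

**Proposition 8.** *Under the hypotheses of Theorem 1,*
$$|Du|\le C\big(1+M+\operatorname{osc}_{Q_1}u\big)^{p_*/2}\quad\text{in }Q_{3/4},$$
*with $C$ universal.*

*Proof.* Let $r_0$ be given by Lemma 7 for a large universal $C_0$. Set
$$H=1+M+\frac{2\operatorname{osc}u}{r_0},\qquad d(y,t)=(1-|y|^2)(1+t),$$
$$r_i=H(d/H)^{p_*/p_i},\qquad T=H^2(d/H)^{p_*},\qquad S(y,t)=\bigoplus_ir_iI_{E_i}.$$
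Note that $r_i\le d$ and $T\le d^2$. Consider
$$\Phi=u(x,t)-u(y,t)-H\,\omega\big(|S(y,t)^{-1}(x-y)|\big)$$
on the set where $(y,t)\in Q_1$ and $|S^{-1}(x-y)|\le r_0$. There $|x-y|\le d/4$, so $x\in B_1$.

Suppose $\sup\Phi>0$. By uniform continuity, $\limsup\Phi\le0$ as $d\to0$. Also $\Phi\le0$ when $|S^{-1}(x-y)|$ equals $0$ or $r_0$. So the supremum is attained at a backward local maximum $(\bar x,\bar y,\bar t)$ with $0<|S^{-1}(\bar x-\bar y)|<r_0$. Let $\bar d,\bar S,\bar T$ be the values of $d,S,T$ at $(\bar y,\bar t)$.

Apply the scaling (2) at $(\bar y,\bar t)$, with $\bar P=0$ and parameters $\bar S,\bar T,H$. Since $T(H/r_i)^{\gamma_i}/r_i^2=1$, formula (3) gives $\tilde u\in\mathcal S(V,1)$. The test function takes the form in Lemma 7, with $\chi=0$ and
$$B=\bigoplus_i\tilde d^{\,-p_*/p_i}I_{E_i},\qquad\tilde d(y,t)=\frac{d(\bar y+\bar Sy,\ \bar t+\bar Tt)}{\bar d}.$$
At the origin $\tilde d=1$, and $|D\tilde d|,\|D^2\tilde d\|,|\tilde d_t|\le2$. This contradicts Lemma 7.

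Thus $\Phi\le0$. Letting $x\to y$, we get $|Du|\le\max_iH/r_i\le(H/d)^{p_*/2}$. ∎

**Proposition 9.** *Let $u_k\in\mathcal S(W^k,M_k)$ in $Q_2$, where the $W^k$ are normalized weights with $(a^k,b^k)\to(a,b)$. Suppose that $M_k\to0$, that $|Du_k|\le L$, and that $u_k\to\bar P\cdot x+g(t)$ uniformly for some function $g$. Then $\sup_{Q_1}|Du_k-\bar P|\to0$.*

*Proof.* If $a_i+b_i\bar P_i=0$, then $b_i>0$, and we set $P^k_i=-a_i^k/b_i^k$ for large $k$. Otherwise set $P_i^k=\bar P_i$. Then $P^k\to\bar P$.

Fix a small $\epsilon>0$ and let $v_k=(u_k-P^k\cdot x)/\epsilon$. By (3), its weight is
$$P_i\mapsto V_i\big(a_i^k+b_i^kP_i^k+\epsilon b_i^kP_i\big).$$
In the first case this equals $(\epsilon b_i^k)^{\gamma_i}V_i(P_i)$. In the second case its norm is bounded below on $\{|P_i|\le1\}$. So for large $k$ these weights satisfy $\mathrm H(C_0)$, with $C_0$ depending on $\epsilon$ but not on $k$. Also $M_k/\epsilon\le1$. Enlarge $C_0$ so that $C_0\ge2n+2\sqrt{L/\epsilon}$, and let $r_0$ be as in Lemma 7.

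For $(x_0,t_0)\in Q_1$, consider
$$v_k(x,t)-v_k(y,t)-\omega(|x-y|)-|y-x_0|^2-(t_0-t)$$
on the set $|y-x_0|\le\frac12$, $|x-y|\le r_0$, $t_0-1\le t\le t_0$.

The spatial oscillation of $v_k$ tends to zero, uniformly in $t$. So for large $k$, independently of $(x_0,t_0)$, a positive maximum would be a backward local maximum with $x\ne y$. At that point $|y-x_0|^2\le(L/\epsilon)|x-y|$. Lemma 7, with $B\equiv I$, excludes this.

The function is therefore nonpositive. Taking $(y,t)=(x_0,t_0)$ gives $|Dv_k|\le1$ in $Q_1$. That is, $|Du_k-P^k|\le\epsilon$. ∎

## 4. A strong maximum principle for the gradient

Split $\mathbb R^n=E'\oplus E''$, where each summand is a sum of blocks $E_i$. We allow $E''=\{0\}$. Fix a unit vector $e\in E'$ and a constant $c>0$. Let $W$ be a weight such that, in a neighbourhood of the origin:

- every $W_i$ is $\theta$-Hölder;
- if $E_i\subset E'$, then $W_i$ is Lipschitz and $|W_i|$ is bounded below by a positive constant.

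No ellipticity is assumed in $E''$.

**Proposition 10.** *For all $d,R>0$ there is $\delta_0>0$, depending only on $d,R,c,W$ and the universal data, with the following property. Let $U\in\mathcal S(W,0)$ in $\mathbb R^n\times[-1,0]$ be Lipschitz in $x$. Suppose its gradient $q=DU$ satisfies*
$$e\cdot q+c|q|^2+c|q''|\le0,\tag{5}$$
*where $q''$ is the component of $q$ in $E''$. If $\operatorname{osc}_{B_R}U(\cdot,-1)\ge d$, then*
$$U(\tfrac s2e,0)-U(-\tfrac s2e,0)\le-\delta_0s\qquad\text{for }0<s\le1.$$

*Proof.* For $x,y\in\mathbb R^n$ write
$$\bar x=\frac{x+y}2,\qquad z=x-y=se+\zeta+z'',$$
with $s\in\mathbb R$, $\zeta\in E'\cap e^\perp$ and $z''\in E''$.

**Step 1. A two-point inequality.** If $s>0$ and $|z''|\le cs$, then (5) gives
$$q\cdot z\le-cs|q|^2+|q||\zeta|\le h(z):=\frac{|\zeta|^2}{4cs}.$$
Consequently,
$$U(x,t)-U(y,t)\le h(x-y)\qquad\text{whenever }s>0\text{ and }|z''|\le cs.\tag{6}$$

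**Step 2. The barrier.** We will choose constants in the order
$$K_1\ge1,\qquad K_2>K_1,\qquad\varepsilon>0,\qquad K_3\ge1,\qquad\delta>0.$$
The letter $C^*$ denotes constants that may depend on all of these except $\delta$. Put
$$L=K_2+2+2\sqrt{K_1+2},\qquad k=\frac2c,\qquad\Upsilon(r)=r-\frac{r^2}4,\qquad\rho(s)=\varepsilon s^{1+\beta}.$$
Choose $\varepsilon$ so that $\frac4\beta\rho'\le1/L$ on $(0,L]$. Then $\frac4\beta\rho\le\min(1,s)$ there.

For $0<s\le L$ and $-1\le t\le0$, define
$$\varphi=\Upsilon(s+K_2t)+\frac4\beta\rho(s)-\sqrt{\rho(s)^2+k^2|z''|^2}-|\bar x|^2-K_1t,$$
$$\psi=\exp(K_3\varphi)-1.$$
Let $\mathcal D$ be the set of such $(x,y,t)$ with $\varphi>0$. We abbreviate $\Upsilon'=\Upsilon'(s+K_2t)$.

From $\Upsilon(r)\le r$ and $\Upsilon=1-(\Upsilon')^2$ we obtain
$$\varphi+k|z''|+|\bar x|^2+(K_2-K_1)|t|\le2s,\tag{7}$$
$$\varphi+k|z''|+|\bar x|^2+(\Upsilon')^2\le K_1+2.\tag{8}$$
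Hence on $\mathcal D$ we have
$$|z''|<cs,\qquad|\bar x|^2<2s,\qquad s<L,\qquad\psi\le C^*s,\qquad|D_{x,y}\varphi|\le C^*.$$

We claim that, for a suitable choice of the constants,
$$\Phi:=U(x,t)-U(y,t)-2h(z)+\delta\psi\le0\quad\text{on }\mathcal D.\tag{9}$$
This proves the proposition. Indeed, for $t=0$, $\bar x=0$ and $z=se$ with $0<s\le1$, we have $h=0$ and $\psi\ge\varphi\ge s/2$. So $\delta_0=\delta/2$ works.

**Step 3. The initial time.** Choose $x_1,x_2\in\overline B_R$ with $U(x_1,-1)-U(x_2,-1)\ge d$. Let $(x,y,-1)\in\mathcal D$.

By (8), each of $x-x_2$ and $x_1-y$ has the form $z/2+v$ with $|v|\le R_1:=R+\sqrt{K_1+2}$. Also $k|z''|\le K_1+2$. By (7), $s>(K_2-K_1)/2$.

So if $K_2$ is large, both vectors lie in the cone where (6) applies, and their $e$-components are at least $2s/5$. Moreover,
$$h(z/2+v)\le\frac{\frac38|\zeta|^2+3R_1^2}{8cs/5}\le h(z)+\frac{2R_1^2}{cs}.$$
Applying (6) twice gives
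$$U(x,-1)-U(y,-1)\le-d+h(x-x_2)+h(x_1-y)\le-d+2h(z)+\frac{4R_1^2}{cs}.$$
Fix $K_2$, depending on $K_1,R,d,c$, so large that the last term is also at most $d/2$. Then $\Phi\le-d/2+C^*\delta<0$ at $t=-1$, provided $\delta$ is small.

**Step 4. The inequality at a positive maximum.** Suppose (9) fails. By (6), $\Phi\le\delta\psi-h$ on $\mathcal D$. Together with (7) and (8), this shows that the superlevel sets of $\Phi$ at positive levels are compact in $\mathcal D$. So $\Phi$ attains a positive maximum. By Step 3 it occurs at a time $t>-1$, and it is a backward local maximum.

At that point $h<\delta\psi\le C^*\delta s$, and therefore
$$|\zeta|/s\le C^*\sqrt\delta.$$
We apply Lemma 6 to $\phi=2h-\delta\psi$. Put $b=\delta K_3\exp(K_3\varphi)$, so that $0<b\le C^*\delta$. Then
$$|P|+|Q|\le C^*\sqrt\delta,\qquad|P-Q|=2b|\bar x|\le3b\sqrt s,\qquad\phi_t=b(K_1-K_2\Upsilon').\tag{10}$$
For small $\delta$ we have $|\zeta|\le s$, and $P,Q$ lie in the neighbourhood where the hypotheses on $W$ hold.

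Decompose $w=\xi-\eta$ as $w_se+w_\zeta+w''$, in the same way as $z$. Direct differentiation gives
$$2D^2h[w]=\frac1{cs}\Big|w_\zeta-\frac{w_s\zeta}s\Big|^2,$$
$$D^2\sqrt{\rho^2+k^2|z''|^2}\,[w]\le\frac{k^2}\rho|w''|^2+\Big(\frac{(\rho')^2}\rho+\rho''\Big)w_s^2,$$
$$\frac4\beta\rho''-\rho''-\frac{(\rho')^2}\rho=\varepsilon(1+\beta)(3-2\beta)s^{\beta-1}\ge\varepsilon s^{\beta-1}.$$
The terms $\Upsilon$ and $-|\bar x|^2$ contribute $\frac12w_s^2+\frac12|\xi+\eta|^2\le|\xi|^2+|\eta|^2$ to $-D^2\varphi$.

Hence the Hessian hypothesis of Lemma 6 holds with $\tau=b$ and
$$Z[w]=\frac1{cs}\Big|w_\zeta-\frac{w_s\zeta}s\Big|^2+\frac{bk^2}\rho|w''|^2,$$
$$N[(\xi,\eta)]=b\,\varepsilon s^{\beta-1}w_s^2+bK_3\big(D_{x,y}\varphi\cdot(\xi,\eta)\big)^2.$$
Since $N[(0,w)]\le C^*bs^{-1}|w|^2$, for small $\delta$ we may take
$$\kappa_i=\frac3{cs}\quad(E_i\subset E'),\qquad\kappa_i=C^*b\,s^{-1-\beta}\quad(E_i\subset E'').$$
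The small factor $b$ in the second expression is what the corner term $c|q''|$ in (5) provides. It makes Hölder continuity of the degenerate weights sufficient. Indeed, by (10) and $2\beta\le\theta/2$,
$$\sum_i\kappa_i|W_i(P_i)-W_i(Q_i)|\le Cb\,s^{-1/2}+C^*b\,\delta^\theta s^{\beta-1},$$
where $C$ depends only on $c$, $W$ and $J$.

Choose $\nu=e+\zeta/s\in E'$. Then $Z[\nu]=0$ and $|\nu|_P^2\le C$. The variation $(\nu,-\nu)$ leaves $\bar x$ and $z''$ fixed, and $\varphi$ does not depend on $\zeta$. So
$$D_{x,y}\varphi\cdot(\nu,-\nu)=2\partial_s\varphi\ge2\Upsilon'.$$

Apply Lemma 6 and divide by $b$. For small $\delta$, the error $C^*\delta^\theta s^{\beta-1}$ is absorbed by half of the term containing $\varepsilon s^{\beta-1}$. We obtain
$$K_1-K_2\Upsilon'+c_1\varepsilon s^{\beta-1}+2c_1K_3(\Upsilon')_+^2\le C_1(1+s^{-1/2}).\tag{11}$$
Here $c_1,C_1>0$ depend only on $c$, $W$ and the universal data.

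**Step 5. Choice of the constants.** Set $K_1=2C_1+2$. This determines $K_2$ by Step 3, and then $\varepsilon$ by Step 2.

Since $\beta<\frac12$, there is $s_0\in(0,1)$ such that
$$c_1\varepsilon s^{\beta-1}>C_1(1+s^{-1/2})\qquad\text{for }0<s\le s_0.$$
Choose $K_3\ge1$ with
$$4c_1K_3\ge K_2^2,\qquad c_1K_3/4>C_1(1+s_0^{-1/2}).$$
Finally, take $\delta$ as small as Steps 3 and 4 require.

The first condition on $K_3$ gives $-K_2\Upsilon'+c_1K_3(\Upsilon')_+^2\ge-1$. So (11) implies
$$2C_1+1+c_1\varepsilon s^{\beta-1}+c_1K_3(\Upsilon')_+^2\le C_1(1+s^{-1/2}).$$
This is impossible for $s\ge1$, and it is impossible for $s\le s_0$ by the choice of $s_0$. For $s_0<s<1$ we have $s+K_2t<1$, hence $\Upsilon'>\frac12$, and the inequality contradicts the second condition on $K_3$. This proves (9). ∎

## 5. The Liouville theorem

**Theorem 11.** *Let $W$ be normalized, and let $u\in\mathcal S(W,0)$ in $\mathbb R^n\times(-\infty,0]$ have bounded spatial gradient. Then $Du$ is constant.*

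*Proof.* Put $P_i^*=-a_i/b_i$ if $b_i>0$, and $P_i^*=0$ if $b_i=0$. Each $W_i$ is locally $\theta$-Hölder, and it is smooth and nonzero away from $P_i^*$.

Let $\Sigma$ be the closure of the set of values of $Du-P^*$ at points of spatial differentiability. Choose $P^0\in\Sigma$ maximizing
$$\mathcal F(P)=|P|^2+\sum_i|P_i|.$$
If $P^0=0$, then $\Sigma=\{0\}$ and we are done.

Otherwise, let $E'$ be the sum of the blocks with $P_i^0\ne0$, and let $E''$ be the sum of the others. Set
$$\xi=2P^0+\sum_{P_i^0\ne0}\frac{P_i^0}{|P_i^0|}\in E'\setminus\{0\}.$$
If $P^0+q\in\Sigma$, convexity of the norm gives
$$0\ge\mathcal F(P^0+q)-\mathcal F(P^0)\ge\xi\cdot q+|q|^2+|q''|.$$
Thus $U=u-(P^*+P^0)\cdot x$ satisfies (5), with $e=\xi/|\xi|$ and $c=1/|\xi|$. Its weight $W_i(P_i^*+P_i^0+\cdot)$ satisfies the hypotheses of Section 4.

Fix $d,R>0$. Since $P^0\in\Sigma$, there is a point $(x_0,t_0)$ of spatial differentiability with $|DU(x_0,t_0)|<\delta_0(d,R)$. For every $r>0$, the function $U(x_0+rx,t_0+r^2t)/r$ has the same weight and satisfies (5). It violates the conclusion of Proposition 10 as $s\to0$. Hence
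$$\operatorname*{osc}_{B_{Rr}(x_0)}U(\cdot,t_0-r^2)\le dr\qquad\text{for every }r>0.\tag{12}$$

Now let $U_j(x,t)=\big(U(jx,j^2t)-U(0,0)\big)/j$. By Lemma 4, a subsequence converges locally uniformly in $\mathbb R^n\times(-\infty,0]$ to some $U_\infty$. Fix $t<0$, use (12) with $r^2=t_0-j^2t$, and let $j\to\infty$. This gives
$$\operatorname*{osc}_{B_{R\sqrt{|t|}}}U_\infty(\cdot,t)\le d\sqrt{|t|}.$$
Since $d$ and $R$ are arbitrary, $U_\infty$ does not depend on $x$.

Apply Proposition 9 to $U_j+(P^*+P^0)\cdot x\in\mathcal S(W,0)$. Along the subsequence,
$$\sup_{Q_j}|DU|=\sup_{Q_1}|DU_j|\longrightarrow0.$$
Hence $DU\equiv0$. ∎

**Corollary 12.** *For every $\vartheta>0$ there is $R\ge2$, depending only on $\vartheta$ and the universal data, with the following property. Suppose $W$ is normalized, $u\in\mathcal S(W,1/R)$ in $Q_R$, and $|(Du)_i|\le1$ there for every $i$. Then there is $\tilde P$, with all $|\tilde P_i|\le1$, such that $|Du-\tilde P|\le\vartheta$ in $Q_1$.*

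*Proof.* Otherwise there are counterexamples $u_k$ with $R=k$ and $u_k(0,0)=0$. By Lemma 5 and Theorem 11, a subsequence converges locally uniformly to $\tilde P\cdot x+g(t)$, with all $|\tilde P_i|\le1$. Proposition 9 then gives a contradiction. ∎

## 6. Proofs of the main results

### Proof of Theorem 1

By Proposition 8, $|Du|\le L$ in $Q_{3/4}$, for some $L\ge1$ depending only on the permitted quantities. Let $R$ be given by Corollary 12 for $\vartheta=2^{-p_*/2}$. Fix $(x_0,t_0)\in Q_{1/2}$ and set
$$\mu_k=2^{-k}L^{p_*/2},\qquad\rho_k=(\vartheta/R)^k\rho_0,$$
where $\rho_0$ is chosen below.

Given a vector $P^k$, define $m_i^k>0$ and $r_i^k>0$ by
$$(m_i^k)^2\big(|P_i^k|+m_i^k\big)^{\gamma_i}=\mu_k^2,\qquad r_i^k=\frac{\rho_k\mu_k}{m_i^k}.\tag{13}$$
Let $u_k$ be the rescaling (2) with $\bar P=P^k$, $r_i=r_i^k$, $T=\rho_k^2$ and $H=\rho_k\mu_k$. By (3), its weight is
$$P_i\mapsto V_i\Big(\frac{P_i^k+m_i^kP_i}{|P_i^k|+m_i^k}\Big),$$
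which is normalized. Its right-hand side is bounded by $\rho_kM/\mu_k\le\rho_0M/\mu_0$.

Let $\mathcal Q_k$ be the cylinder in the original variables that corresponds to $Q_R$. We construct $P^k$ inductively so that
$$\mathcal Q_k\subset Q_{3/4},\qquad|(Du)_i-P_i^k|\le m_i^k\ \text{ in }\mathcal Q_k\text{ for all }i.\tag{14}$$

Take $P^0=0$, so that $m_i^0\ge L$. Choose $\rho_0$, independently of $(x_0,t_0)$, so small that $\mathcal Q_0\subset Q_{3/4}$ and $\rho_0M/\mu_0\le1/R$. Then (14) holds for $k=0$.

Assume (14) for some $k$. Corollary 12 applies to $u_k$ and provides $\tilde P$. Set $P_i^{k+1}=P_i^k+m_i^k\tilde P_i$. On the cylinder corresponding to $Q_1$,
$$|(Du)_i-P_i^{k+1}|\le\vartheta m_i^k.$$
Since $|P_i^{k+1}|\le|P_i^k|+m_i^k$, we have
$$(\vartheta m_i^k)^2\big(|P_i^{k+1}|+\vartheta m_i^k\big)^{\gamma_i}\le\vartheta^22^{\gamma_i}\mu_k^2\le\mu_{k+1}^2.$$
Thus $m_i^{k+1}\ge\vartheta m_i^k$. It follows that $Rr_i^{k+1}\le r_i^k/2$. Also $R\rho_{k+1}\le\rho_k$. So $\mathcal Q_{k+1}$ lies in the cylinder corresponding to $Q_1$ at step $k$, and (14) holds for $k+1$.

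By (13) and $\mu_0\ge1$,
$$m_i^k\le\mu_k^{2/p_i}\le\mu_0\,2^{-2k/p_*},\qquad r_i^k\ge\rho_0\sigma^k,\qquad\text{where }\sigma=\frac\vartheta{2R}.$$
Therefore $\mathcal Q_k\supset(x_0,t_0)+Q_{\rho_0\sigma^k}$. Define the universal exponent $\alpha\in(0,1)$ by $\sigma^\alpha=2^{-2/p_*}$. Then (14) gives
$$\operatorname*{osc}_{(x_0,t_0)+Q_r}Du\le Cr^\alpha\qquad\text{for }0<r\le\rho_0.$$

This holds at every point of $Q_{1/2}$. So $u$ is differentiable in $x$ there, and $Du$ satisfies the stated Hölder estimate. Lemma 4, with $\bar P=Du(x_0,t_0)$ and $\ell=Cr^\alpha$, gives the estimate in time. ∎

### Proof of the corollaries

Corollary 3 follows from Theorem 1 and Section 2.1, with $M=\|f\|_\infty$.

For Corollary 2, put $\mathbf a(P)=(|P_i|^{p_i-2}P_i)_i$. This is a monotone $C^1$ vector field. Let $u$ be a continuous weak solution of $u_t-\operatorname{div}\mathbf a(Du)=f$, with $\partial_iu\in L^{p_i}_{\rm loc}$ and, locally, $|f|\le M$. We recall why $u$ satisfies the viscosity inequalities.

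Suppose a smooth $\phi$ touches $u$ strictly from above at an interior point, and that $\phi_t-\operatorname{div}\mathbf a(D\phi)>M$ in a neighbourhood of that point. For small $\epsilon>0$, the function $w=(u-\phi+\epsilon)_+$, restricted to a small such neighbourhood, is nonzero and compactly supported. Test the difference of the two equations with $w$, after mollification. The time derivative term integrates to zero, and we obtain
$$\int_{\{w>0\}}\big(\mathbf a(Du)-\mathbf a(D\phi)\big)\cdot(Du-D\phi)<0.$$
This contradicts monotonicity. The supersolution inequality is symmetric.

By Section 2.1(b), $u\in\mathcal S(V,M)$ locally, with $\gamma_i=p_i-2$. Theorem 1 applies after scaling. The elliptic equation is the time-independent case.

It remains to check continuity in the two listed cases. If all $p_i=p$, then $\mathbf a(P)\cdot P\ge c|P|^p$ and $|\mathbf a(P)|\le C|P|^{p-1}$. Under these conditions, $W^{1,p}_{\rm loc}$ solutions with bounded $f$ are continuous by the classical theory [LU, Chapter 4]. For arbitrary $p_i\ge2$, locally bounded local minimizers are locally Lipschitz by [BB2, Theorem 1.1]. ∎

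## References

- **[BB1]** P. Bousquet, L. Brasco, *$C^1$ regularity of orthotropic $p$-harmonic functions in the plane*, Anal. PDE 11 (2018), 813–854.
- **[BB2]** P. Bousquet, L. Brasco, *Lipschitz regularity for orthotropic functionals with nonstandard growth conditions*, Rev. Mat. Iberoam. 36 (2020); arXiv:1810.03837.
- **[BBLV1]** P. Bousquet, L. Brasco, C. Leone, A. Verde, *On the Lipschitz character of orthotropic $p$-harmonic functions*, Calc. Var. PDE 57 (2018), Art. 88.
- **[BBLV2]** P. Bousquet, L. Brasco, C. Leone, A. Verde, *Gradient estimates for an orthotropic nonlinear diffusion equation*, Adv. Calc. Var. 16 (2023).
- **[BD]** I. Birindelli, F. Demengel, *Existence and regularity results for fully non linear operators on the model of the pseudo Pucci's operators*, arXiv:1511.07850.
- **[CEG]** M. G. Crandall, L. C. Evans, R. F. Gariepy, *Optimal Lipschitz extensions and the infinity Laplacian*, Calc. Var. PDE 13 (2001), 123–139.
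- **[CIL]** M. G. Crandall, H. Ishii, P.-L. Lions, *User's guide to viscosity solutions of second order partial differential equations*, Bull. Amer. Math. Soc. 27 (1992), 1–67.
- **[DB]** E. DiBenedetto, *Degenerate Parabolic Equations*, Springer, 1993.
- **[De]** F. Demengel, *Lipschitz interior regularity for the viscosity and weak solutions of the pseudo $p$-Laplacian equation*, arXiv:1409.0810.
- **[IJS]** C. Imbert, T. Jin, L. Silvestre, *Hölder gradient estimates for a class of singular or degenerate parabolic equations*, arXiv:1609.01123.
- **[IL]** H. Ishii, P.-L. Lions, *Viscosity solutions of fully nonlinear second-order elliptic partial differential equations*, J. Differential Equations 83 (1990), 26–78.
- **[IS]** C. Imbert, L. Silvestre, *$C^{1,\alpha}$ regularity of solutions of some degenerate fully non-linear elliptic equations*, Adv. Math. 233 (2013), 196–206.
- **[K]** Y. Katgi, *Sharp gradient regularity for planar orthotropic $p$-harmonic functions*, arXiv:2612.15237.
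- **[LLY]** K.-A. Lee, S.-C. Lee, H. Yun, *$C^{1,\alpha}$-regularity for solutions of degenerate/singular fully nonlinear parabolic equations*, J. Math. Pures Appl. 181 (2024).
- **[LLYZ]** S.-C. Lee, Y. Lian, H. Yun, K. Zhang, *Time derivative estimates for parabolic $p$-Laplace equations and applications to optimal regularity*, arXiv:2503.04384.
- **[LOS]** M. Lee, J. Ok, B. Stroffolini, *Lipschitz regularity for orthotropic functionals with general growth*, arXiv:2607.04773.
- **[LR]** P. Lindqvist, D. Ricciotti, *Regularity for an anisotropic equation in the plane*, Nonlinear Anal. 177 (2018), 628–636.
- **[LU]** O. A. Ladyzhenskaya, N. N. Ural'tseva, *Linear and Quasilinear Elliptic Equations*, Academic Press, 1968.
- **[M]** C. Mooney, *Minimizers of convex functionals with small degeneracy set*, Calc. Var. PDE 59 (2020).
- **[UU]** N. Ural'tseva, N. Urdaletova, *The boundedness of the gradients of generalized solutions of degenerate quasilinear nonuniformly elliptic equations*, Vestnik Leningrad Univ. Math. 16 (1984), 263–270.
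- **[W]** J. Wang, *Asymptotic gradient regularity for degenerate or singular fully nonlinear parabolic equations*, arXiv:2610.23683.
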